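\documentclass[11pt]{article}

\usepackage{mathtools,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ret}{Ret}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Shape theorems for activated random walk in $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
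We consider activated random walk on $\Z^d$, $d\geq 2$, started from finitely many particles. We prove that particles released from the origin visit asymptotically a Euclidean ball, which they fill at the critical density, and we identify the limit shape for general sources. This settles the ball, uniformity and quadrature conjectures of Levine and Silvestri. The proof decouples blocks and then, as in internal DLA, combines a donut argument and a rough global upper bound.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Activated Random Walk (ARW) is a system of particles on $\Z^d$, each of which is active or asleep. An active particle performs a simple symmetric random walk with jump rate $1$. When it is alone on its site, it falls asleep at rate $\lambda\in(0,\infty)$, and it wakes up as soon as another particle reaches it. For $\lambda=\infty$ one recovers Internal Diffusion Limited Aggregation (IDLA). Lawler, Bramson and Griffeath \cite{LBG} proved that the IDLA aggregate of a point source is asymptotically a Euclidean ball. Its fluctuations were bounded in \cite{AG,JLS}, extended sources were treated in \cite{LP10}, and sources filling a hyperplane in \cite{CCPR}. For finite $\lambda$, there is a \emph{critical density} $\rho_c=\rho_c(d,\lambda)$ such that an ergodic configuration of active particles with mean $\rho$ a.s.\ fixates if $\rho<\rho_c$ and a.s.\ stays active if $\rho>\rho_c$ \cite{RS,RSZ}. Moreover $0<\rho_c<1$, see \cite{ST,AFG} and the references therein. Levine and Silvestri \cite{LS24} conjectured that ARW obeys the same shape theorems as IDLA, with density $\rho_c$ in place of $1$. In dimension one, after the bounds of \cite{LS21}, the conjecture for a point source was proved by Hoffman, Johnson and Junge \cite{HJJ}, and again by Forien \cite{Forien}. Recent refinements concern local densities on the line \cite{HRS,JJM}, and the complete graph has been studied as well \cite{JKM}.

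The purpose of this paper is to prove these shape theorems in every dimension $d\geq2$. To our knowledge, no limit shape has been established in the literature for any $d\geq 2$ and any finite $\lambda$.

\medskip

Let $\eta:\Z^d\to\N$ be a configuration of finitely many active particles, and let $|\eta|$ be their number. All of them eventually fall asleep. We write $s:\Z^d\to\{0,1\}$ for the final configuration and $A(\eta)$ for the set of sites which hold a particle at some time. When $\eta=n\delta_0$ we write $s_n$ and $A_n$. Let $\B(x,R)$ be the set of lattice points within Euclidean distance $R$ of $x$, let $\B(R)=\B(0,R)$, and let $\omega_d$ be the volume of the unit ball of $\R^d$.

\begin{theorem}[Shape theorem]
\label{thm:ball}
Let $d\geq2$ and $\lambda\in(0,\infty)$, and define $R_n$ by $\rho_c\,\omega_dR_n^d=n$. Almost surely, for every $\eps>0$ and all $n$ large enough,
\[
\B\big((1-\eps)R_n\big)\subset A_n\subset\B\big((1+\eps)R_n\big).
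\]
Moreover, $R_n^{-d}\sum_xs_n(x)\delta_{x/R_n}$ a.s.\ converges weakly to $\rho_c$ times the Lebesgue measure on the unit ball.
\end{theorem}

A few comments are in order. The two assertions are Conjectures 1 and 2 of \cite{LS24}, with the aggregate density identified as $\rho_c$. They hold for any coupling of the different values of $n$. The inclusions concern every site: no hole is left unvisited in the smaller ball, and no particle ever leaves the larger one. The theorem gives no rate for the fluctuations.

Our second main result covers arbitrary sources, by comparison with the divisible sandpile. Let $\Delta f(x)=\frac1{2d}\sum_{y\sim x}f(y)-f(x)$. For $\rho>0$, let $v_\rho$ be the least function $v\geq0$ such that $\eta+\Delta v\leq\rho$ on $\Z^d$, and set
\[
\nu_\rho=\eta+\Delta v_\rho,\qquad F_\rho=\{x:\nu_\rho(x)=\rho\}.
\]
We use the following results of Levine and Peres \cite[Section 3 and Theorem 1.3]{LP09}. The function $v_\rho$ has finite support, contained in $F_\rho$, and $0\leq\nu_\rho\leq\rho$. If $\eta=n\delta_0$ and $\rho\,\omega_dR^d=n$, then for some $C=C(d)$,
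\begin{equation}
\label{eq:LP}
\B(R-C)\subset F_\rho\subset\B(R+C).
\end{equation}

\begin{theorem}[General sources]
\label{thm:general}
Let $d\geq2$, $\lambda\in(0,\infty)$, $K\geq1$, $\eps\in(0,\rho_c/2)$ and $\varphi\in C^\infty(\R^d)$. There exist $\gamma=\gamma(d)>0$ and $N_0$ such that, for all $N\geq N_0$ and all $\eta$ supported in $\B(N)$ with $|\eta|\leq KN^d$, with probability at least $1-\exp(-N^\gamma)$,
\begin{gather}
\big\{x:\B(x,\eps N)\subset F_{\rho_c+\eps}\big\}\subset A(\eta)\subset\big\{x:\dist(x,F_{\rho_c-\eps}\cup\supp\eta)\leq\eps N\big\},\label{eq:inclusions}\\
\Big|\sum_x\big(s(x)-\nu_{\rho_c}(x)\big)\varphi(x/N)\Big|\leq\eps N^d.\label{eq:weak}
\end{gather}
\end{theorem}

\begin{corollary}[Extended sources]
\label{cor:quadrature}
Let $\Omega\subset\R^d$ be a bounded open set whose boundary has measure zero, and start with one particle on each site of $N\Omega\cap\Z^d$. As $N\to\infty$, the measure $N^{-d}\sum_xs(x)\delta_{x/N}$ converges weakly to $\rho_c\one_{\Omega^*}\,dx$, in probability and a.s.\ along the integers. Here $\Omega^*=\{v>0\}$, where $v$ is the unique non-negative compactly supported $C^1$ solution, in the sense of distributions, of
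\begin{equation}
\label{eq:obstacle}
\frac1{2d}\sum_{i=1}^d\partial_i^2v=\rho_c\one_{\{v>0\}}-\one_\Omega .
\end{equation}
\end{corollary}

By the classical theory of quadrature domains (see \cite{Sakai} and \cite{LP10}), $\Omega^*$ is the set characterized by the inequality $\int_\Omega h\geq\rho_c\int_{\Omega^*}h$ for all integrable superharmonic functions $h$ on $\Omega^*$. So Corollary \ref{cor:quadrature} is the quadrature conjecture of \cite{LS24}.

Let us explain why the earlier proofs do not extend. For IDLA, one knows in advance that a filled region has density $1$. For ARW, one has to show that the density left behind is the same everywhere. Consider a block of side $\ell$. If it receives a large \emph{deterministic} input, its final state follows a stationary law which does not depend on that input \cite{LL}. The actual input, however, depends on the randomness inside the block. On the line it consists of two integers, and the proofs of \cite{HJJ,Forien} rest on a superadditivity specific to this situation. For $d\geq2$ it has about $\ell^{d-1}$ coordinates, each fluctuating by at least order $\ell$. The total uncertainty is then as large as the volume of the block.

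Our confinement step parallels the work of Chenavier, Coupier, Penner and Rousselle \cite{CCPR} on IDLA. They first prove a \emph{rough global upper bound}, and then confine the particles by showing that each crossing of a \emph{donut} has a cost. We use donuts twice. First, we surround the core of each block with a donut and count only the particles which cross it. Crossings are much rarer than boundary visits, so their number is nearly a function of the coarse profile of sleeping particles. This decouples the blocks. An entropy argument then shows that the largest density a block can reach is also its typical density. From there we obtain a rough global upper bound: outside the expected shape, the number of jumps per site is small compared with the square of the radius. Second, as in \cite{CCPR}, a sequence of donuts turns this rough bound into the statement that no particle goes there. On the way we need, and prove, that the stationary density of a large cube converges to $\rho_c$ (Propositions \ref{prop:LLN} and \ref{prop:critical}).

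Some other ideas are borrowed. Decoupling by excursions across an annulus is familiar from random interlacements \cite{PT}. The principle that nearly extremal configurations are nearly uniform has a counterpart in stochastic homogenization \cite{AS}. The covering estimate is the classical entropy bound for ellipsoids \cite{KT}.

\medskip

The plan is the following. Section \ref{sec:first} collects the Abelian property and a few estimates. In Section \ref{sec:donut} we decouple the blocks, and in Section \ref{sec:density} we construct the limiting density. The rough global upper bound is proved in Section \ref{sec:rough} and turned into a stabilization result in Section \ref{sec:stab}. Section \ref{sec:shape} contains the proofs of the results above.

\section{First properties}
\label{sec:first}

We fix $d\geq2$ and $p=\lambda/(1+\lambda)$. Unless stated otherwise, $C$ and $c$ are positive constants which depend only on $d$ and may change from line to line. We write $f(B)=\sum_{x\in B}f(x)$ and $f\cdot g=\sum_xf(x)g(x)$. The outer vertex boundary of $B$ is $\partial B$, and $\preceq$ is the stochastic order. A \emph{cube of side $L$} is a translate of $\{1,\dots,L\}^d$.

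\subsection{Abelian property}

We use the site-wise representation of ARW \cite{RS,Rolla}. Each site $x$ carries a stack of independent uniform neighbors of $x$, the \emph{instructions}, and independent Bernoulli($p$) \emph{sleep indicators} $\sigma_x(0),\sigma_x(1),\dots$ In the usual formulation, $\sigma_x(j)=1$ means that a sleep instruction lies between the $j$-th and $(j+1)$-th jump instructions at $x$. Besides these \emph{ordinary} sites, we allow \emph{sleepless} sites, where $\sigma_x\equiv0$, and \emph{traps}, where $\sigma_x\equiv1$.

Let $V$ be finite and $\eta:V\to\N$. \emph{Toppling} $x\in V$ moves one particle from $x$ according to the next instruction, and particles leaving $V$ are killed. If $x$ has been toppled $j$ times, toppling it is \emph{legal} when it holds more than $\sigma_x(j)$ particles. For $m:V\to\N$, let
\[
m[\eta](x)=\eta(x)-m(x)+\sum_{y\in V}\#\{\text{instructions pointing to $x$ among the first $m(y)$ at $y$}\}.
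\]
We say that $m$ is \emph{stabilizing} for $\eta$ if $m[\eta](x)\leq\sigma_x(m(x))$ for all $x\in V$.

\begin{proposition}[Abelian property]
\label{prop:abelian}
Almost surely, all maximal sequences of legal topplings topple each site $x$ the same finite number $u(x)$ of times, and $u$ is the least stabilizing function. Let $s=u[\eta]$ and $\Ret(\eta)=s(V)$. Then:
\begin{enumerate}
\item[(i)] $u$ does not decrease when $\eta$ or $V$ is increased, or when sleep indicators are decreased;
\item[(ii)] for $W\subset V$, the restriction $u|_W$ is the function obtained by stabilizing $\eta+b$ in $W$, where $b(x)$ is the number of jumps from $V\setminus W$ to $x$;
\item[(iii)] if $\eta\leq\eta'$ and $m$ is stabilizing for $\eta'$, then $\sum_xm[\eta'](x)\leq\Ret(\eta)+|\eta'-\eta|$.
\end{enumerate}
\end{proposition}

The function $u$ is the \emph{odometer}. When all sites are ordinary and no particle is killed, this procedure produces the final configuration and the visited set of ARW on $\Z^d$. For an i.i.d.\ initial configuration with mean $\rho$, the results of \cite{RS,RSZ} say that $\sup_Vu(0)$ is a.s.\ finite if $\rho<\rho_c$ and a.s.\ infinite if $\rho>\rho_c$.

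\subsection{Stationary densities}

The first item below is due to Levine and Liang \cite{LL}, the second appears in \cite{Forien}, and the third is the weak stabilization argument of Stauffer and Taggi \cite{ST}.

\begin{proposition}
\label{prop:stationary}
Let $V$ be finite, with sites of deterministic types.
\begin{enumerate}
\item[(i)] If the sites of $W\subset V$ are ordinary and the others are sleepless, then the law of $s$ is the same for all $\eta\geq\one_W$.
\item[(ii)] If $\eta\leq\eta'$, then $\Ret(\eta)\preceq\Ret(\eta')$.
\item[(iii)] If $z$ is ordinary, then $\PP(s(z)=1)\geq p\,\PP(z\text{ is visited})$.
\end{enumerate}
\end{proposition}

Let $Q$ be a cube of side $\ell$ and let $0\leq r<\ell/2$ be an integer. The \emph{core} $Q^\circ$ is the concentric cube of side $\ell-2r$, and the \emph{donut} is $\D_Q=Q\setminus Q^\circ$. Make the donut sleepless, stabilize in $Q$, and set
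\[
S_{\ell,r}=\ell^{-d}\Ret(\one_{Q^\circ}),\qquad S_\ell=S_{\ell,0}.
\]
In Proposition \ref{prop:stationary}(i) we may take $\eta=\one_V$ whatever $W$ is. By Proposition \ref{prop:abelian}(i), the number of retained particles is therefore stochastically non-decreasing in $W$. In particular,
\begin{equation}
\label{eq:monotone}
S_{\ell,r'}\preceq S_{\ell,r}\preceq S_\ell\qquad\text{for }r\leq r'.
\end{equation}

\subsection{Counting moves and estimating potentials}

The next two lemmas are proved in Section \ref{sec:aux}. The first one holds whatever rule is used to stop the particles.

\begin{lemma}
\label{lem:count}
Consider an a.s.\ absorbed Markov chain on a finite set, and a set $\mathcal E$ of transitions. Let $g(y)$ be the expected number of transitions in $\mathcal E$ made from the initial state $y$, and let $\Gamma\geq\max(1,\max g)$. Particles start from a deterministic configuration $\eta$ and move one at a time, each move being a fresh step of the chain. The past and some independent randomness determine which particle moves and when the procedure stops. Let $s$ be the final configuration and $Z$ the number of moves in $\mathcal E$. Then, for $\kappa\in(0,1]$ and $T>0$,
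\[
\PP\big(|Z-(\eta-s)\cdot g|>\kappa\,\eta\cdot g+C\Gamma T/\kappa\big)\leq2e^{-T}.
\]
\end{lemma}

Let $G_V(x,y)$ be the expected number of visits to $y$ by a simple random walk started at $x$ and killed when it leaves $V$. The function $G_Vf=\sum_yG_V(\cdot,y)f(y)$ vanishes outside $V$, and $-\Delta G_Vf=f$ on $V$. When $V$ is a cube of side $L\geq2$, we write $G=G_V$ and $\|f\|^2=L^{-d}\sum_{x\in V}f(x)^2$. Recall that $G(x,y)\leq C\log L$ and $G\one\leq CL^2$ \cite{LawlerLimic}.

\begin{lemma}
\label{lem:potential}
Let $V$ be a cube of side $L\geq2$ and let $f:V\to[-1,1]$.
\begin{enumerate}
\item[(i)] $|Gf(x)-Gf(y)|\leq CL|x-y|$ for all $x,y\in\Z^d$.
\item[(ii)] If $V$ is tiled by cubes of side $\ell$, on each of which $f$ has sum zero, then $|Gf|\leq CL\ell$.
\item[(iii)] Let $2\leq r\leq\ell$. In a family of disjoint cubes $Q$ of side $\ell$, at most $Cr^{-d-4}L^d\|Gf\|^2$ satisfy $\max_{\partial Q}|Gf|>r^2$.
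\item[(iv)] For every integer $J\geq1$, the ball $\{h:\|h\|\leq1\}$ can be split into at most $e^{CJ^d}$ classes such that $\|Gh-Gh'\|\leq CL^2/J^2$ whenever $h$ and $h'$ are in the same class.
\end{enumerate}
\end{lemma}

\subsection{Proofs of Propositions \ref{prop:abelian} and \ref{prop:stationary}}

\begin{proof}[Proof of Proposition \ref{prop:abelian}]
Let $m$ be stabilizing, and suppose that a legal sequence is about to exceed $m$ for the first time, at the site $x$. At that moment $x$ has toppled $m(x)$ times, and every site $y$ at most $m(y)$ times. So $x$ holds at most $m[\eta](x)\leq\sigma_x(m(x))$ particles, and the toppling is not legal. Hence legal sequences are bounded by $m$. A stabilizing function exists a.s., since we can walk all the particles out of $V$. A maximal legal sequence is stabilizing, and the first assertion follows.

In (i), the new odometer is stabilizing for the old system. In (ii), the topplings made in $W$ remain legal if the particles of $b$ are present from the start, and they are stabilizing for $\eta+b$. In (iii), $m$ is stabilizing for $\eta$, so $u\leq m$ and $u$ kills no more particles than $m$ does. This reads $|\eta|-\Ret(\eta)\leq|\eta'|-\sum_xm[\eta'](x)$.
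\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stationary}]
For (i), walk the particles of $\eta-\one_W$ out of $V$ one by one. These topplings are legal and no sleep indicator is inspected. We are left with $\one_W$, and with fresh instructions and indicators.

For (ii), walk the particles of $\eta'-\eta$ out of $V$, legally or not, and then stabilize $\eta$ with the remaining instructions and indicators. The total count is stabilizing for $\eta'$, and the number of particles it leaves has the law of $\Ret(\eta)$. Now apply Proposition \ref{prop:abelian}(iii) to $\eta'$ and itself.

For (iii), first stabilize with $z$ turned into a trap. These topplings are legal and do not depend on $\sigma_z$. If $z$ is not visited, the true stabilization is complete. Otherwise $z$ holds one particle. With conditional probability $p$ the current indicator at $z$ equals $1$, and then the true stabilization is complete with $s(z)=1$.
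\end{proof}

\section{The donut method}
\label{sec:donut}

In this section we compare the blocks of a large system with independent stationary blocks. Let $V=\{1,\dots,L\}^d$, or a translate of it, and let $\eta:V\to\N$ be deterministic. We assume that the integers $k,\ell,L,r$ satisfy
\begin{equation}
\label{eq:H}
k\geq k_*,\qquad\ell\geq k^{100d},\qquad k\ell\leq L<(k+1)\ell,\qquad\frac\ell k\leq r\leq\frac\ell4,\qquad\sum_zG\eta(z)\leq kL^{d+2}.
\end{equation}
Here $k_*\geq5$ is a large constant depending only on $d$. In particular $\eta=\one_V$ is allowed. The set $\{1,\dots,k\ell\}^d$ is tiled by $k^d$ cubes of side $\ell$. We fix some of them, call them \emph{blocks}, and give each block a donut of width $r$.

We consider two systems in $V$. In the \emph{full} system all sites are ordinary. In the \emph{diluted} system the sites in the cores of the blocks are ordinary and all the others are sleepless. In either system, $u$ is the odometer, $s$ is the final configuration, and
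\[
w=G(\eta-s).
\]
Given $f:V\to[0,1]$, we say that a block $Q$ is \emph{$f$-close} if $|Gs-Gf|\leq r^2$ on $\partial Q$.

\begin{proposition}
\label{prop:donut}
There is a constant $C_0\geq1$ with the following property. Under \eqref{eq:H}, each system can be constructed together with an event $\mathcal G$ of probability at least $1-e^{-\sqrt\ell}$, on which
\begin{equation}
\label{eq:uw}
|u-w|\leq\frac{w+CL^2}{k}\quad\text{on }V.
\end{equation}
Moreover, for each deterministic $f:V\to[0,1]$, there are independent random variables $X_Q^f$, indexed by the blocks, such that:
\begin{enumerate}
\item[(i)] In the full system, $X_Q^f\preceq S_{\ell,r}$. On $\mathcal G$, every $f$-close block satisfies $\ell^{-d}s(Q)\leq X_Q^f+Cr/\ell$.
\item[(ii)] In the diluted system, on $\mathcal G$, every $f$-close block satisfies $\ell^{-d}s(Q)\geq X_Q^f-Cr/\ell$. If $\eta\geq1$ on $Q^\circ$, or if $G(\eta-f)\geq C_0\ell^2$ on $\partial Q$, then the law of $X_Q^f$ is within total variation distance $e^{-\sqrt\ell}$ of that of $S_{\ell,r}$.
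\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: colors.} A particle becomes red whenever it is in the core of a block, and stays red until it leaves that block. Otherwise it is white. Each site of a donut gets two independent stacks of instructions, one for each color, and keeps a single sequence of sleep indicators, indexed by its total number of topplings. We stabilize by choosing, according to a fixed rule, a legal site and a particle on it. That particle uses the next instruction of its own color. Each move is a fresh uniform step, so $(u,s)$ has the correct law. The position and color of a particle evolve as a Markov chain, absorbed on leaving $V$.

Fix a block $Q$. For $x\in Q^\circ$, let $b(x)$ be the number of jumps of white particles to $x$. It vanishes unless $x$ belongs to the set $I$ of core sites adjacent to $\D_Q$. For $y\in\D_Q$, let $h_x(y)$ be the probability that a walk from $y$ leaves $\D_Q$ by stepping on $x$. Each $z\in\partial Q$ has a unique neighbor $z^*\in Q$, and we set $a_x(z)=h_x(z^*)/2d$. A white stay in $\D_Q$ begins either at time zero or with a jump from $\partial Q$. Hence a single particle started at $y$, and never stopped inside $V$, contributes to $b(x)$ on average
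\begin{equation}
\label{eq:gx}
g_x=\sum_{z\in\partial Q}G(y,z)a_x(z)+h_x(y)\one_{\{y\in\D_Q,\ \text{the particle is white}\}}.
\end{equation}

\emph{Step 2: the event $\mathcal G$.} We apply Lemma \ref{lem:count} to each $u(z)$ and each $b(x)$, with $\Gamma=C\log L$, $\kappa=\ell^{-1/6}$ and $T=\ell^{2/3}$. Then $C\Gamma T/\kappa\leq\ell^{6/7}$. Let $\mathcal G$ be the event that all the resulting estimates hold. There are at most $2L^d\leq2\ell^{2d}$ of them, so $\PP(\mathcal G^c)\leq e^{-\sqrt\ell}$. On $\mathcal G$ we have $|u-w|\leq\kappa G\eta+\ell^{6/7}$. Since $G\eta\leq w+CL^2$, this gives \eqref{eq:uw}. Let $s_0\leq1$ be the final configuration of white particles. By \eqref{eq:gx}, on $\mathcal G$,
\[
\Big|b(x)-\sum_{z\in\partial Q}w(z)a_x(z)-\sum_{y\in\D_Q}(\eta-s_0)(y)h_x(y)\Big|\leq\kappa\,\eta\cdot g_x+\ell^{6/7}.
\]

\emph{Step 3: deterministic inputs.} For $x\in I$, define the deterministic quantities
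\begin{align*}
\beta(x)&=\sum_{z\in\partial Q}G(\eta-f)(z)\,a_x(z)+\sum_{y\in\D_Q}\eta(y)h_x(y),\\
e(x)&=r^2\sum_{z\in\partial Q}a_x(z)+\sum_{y\in\D_Q}h_x(y)+\kappa\,\eta\cdot g_x+\ell^{6/7},
\end{align*}
and set $\beta=e=0$ elsewhere. On $\mathcal G$, if $Q$ is $f$-close, then $|b-\beta|\leq e$.

Let us sum $e$ over $I$. By the gambler's ruin estimate, a walk from $z^*$ crosses the donut before leaving $Q$ with probability at most $1/r$. So $\sum_{x,z}a_x(z)\leq\ell^{d-1}/r$. Next, $\sum_{x,y}h_x(y)\leq\#\D_Q\leq2dr\ell^{d-1}$. Each crossing is followed by a stay in $Q$ of mean duration at least $r^2$, and these stays are disjoint. Therefore
\[
\kappa\sum_x\eta\cdot g_x\leq\kappa r^{-2}\sum_zG\eta(z)\leq Ck^{d+5}\ell^{d-1/6}\leq C\ell^d/k.
\]
Finally, $\#I\cdot\ell^{6/7}\leq C\ell^d/k$. Since $\ell/k\leq r$, we get $e(I)\leq Cr\ell^{d-1}$.

Now define three configurations on $Q^\circ$:
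\[
\xi=\eta+b,\qquad\xi^-=\eta+\lceil\beta-e\rceil_+,\qquad\xi^+=\eta+\lfloor\beta+e\rfloor_+.
\]
The last two are deterministic. On $\mathcal G$, if $Q$ is $f$-close, then
\begin{equation}
\label{eq:sandwich}
\xi^-\leq\xi\leq\xi^+\qquad\text{and}\qquad|\xi^+-\xi^-|\leq Cr\ell^{d-1}.
\end{equation}

We shall stabilize configurations in $Q$ alone, using the red instructions of $Q$ and the sleep indicators of $Q^\circ$. These data are independent for different blocks. We write $\Ret_1$ for the number of retained particles when the donut is made of traps, and $\Ret_0$ when it is sleepless. Let $m$ count the topplings of red particles in $Q$ during the stabilization of $V$. Computed with the red instructions, $m[\xi]$ is the final configuration of red particles in $Q$. Notice that $m=u$ on the core.

\emph{Step 4: the full system.} Each site of the donut ends with at most one particle. So $m$ is stabilizing for $\xi$ when the donut is made of traps. By Proposition \ref{prop:abelian}(iii) and \eqref{eq:sandwich}, on $\mathcal G$ and for an $f$-close block,
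\[
s(Q)\leq\sum_xm[\xi](x)+\#\D_Q\leq\Ret_1(\xi^-)+Cr\ell^{d-1}.
\]
Set $X_Q^f=\ell^{-d}(\Ret_1(\xi^-)-\#\D_Q)$. A trap which starts with one particle acts like an empty sleepless site. Thus, by Proposition \ref{prop:stationary}(ii),
\[
\Ret_1(\xi^-)\preceq\Ret_1(\xi^-+\one_Q)=\#\D_Q+\Ret_0(\xi^-+\one_{Q^\circ}).
\]
By Proposition \ref{prop:stationary}(i), the last term has the law of $\ell^dS_{\ell,r}$. This proves (i).

\emph{Step 5: the diluted system.} Here the donut ends up empty. The red topplings are legal and stabilizing for $\xi$ in $Q$ with a sleepless donut, so $s(Q)=\Ret_0(\xi)$. Set $X_Q^f=\ell^{-d}\Ret_0(\xi^+)$. Proposition \ref{prop:abelian}(iii), applied to the odometer of $\xi^+$, gives $\Ret_0(\xi^+)\leq\Ret_0(\xi)+|\xi^+-\xi|$ whenever $\xi\leq\xi^+$. With \eqref{eq:sandwich}, this is the desired inequality. If $\eta\geq1$ on $Q^\circ$, then $X_Q^f$ has the law of $S_{\ell,r}$.

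Assume instead that $G(\eta-f)\geq C_0\ell^2$ on $\partial Q$. Since $e\geq1$ on $I$, we have $\xi^+\geq\beta$. For $y\in Q^\circ$, the strong Markov property and the symmetry of $G_Q$ give
\[
G_Q\xi^+(y)\geq C_0\ell^2\sum_{z\in\partial Q}\sum_{x\in I}a_x(z)G_Q(x,y)=C_0\ell^2\sum_{z\in\partial Q}\frac{G_Q(y,z^*)}{2d}=C_0\ell^2,
\]
the last sum being the probability that a walk from $y$ leaves $Q$. Start the stabilization of $\xi^+$ by treating the core sites as traps. These topplings are legal and inspect no sleep indicator. By Lemma \ref{lem:count}, with probability at least $1-e^{-\sqrt\ell}$, every $y\in Q^\circ$ topples at least
\[
(1-\kappa)G_Q\xi^+(y)-G_Q\one(y)-\ell^{6/7}
\]
times. This number is positive if $C_0$ is large enough. In that case we have reached the configuration $\one_{Q^\circ}$, with fresh instructions and indicators. This proves (ii).
\end{proof}

A first way to use Proposition \ref{prop:donut} is to sum over all possible profiles $f$. In the diluted system, we call a block \emph{fed} if $\eta\geq1$ on $Q^\circ$ or if $w\geq2C_0\ell^2$ on $\partial Q$.

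\begin{corollary}
\label{cor:blocks}
Assume \eqref{eq:H}, and let $\rho\in\R$ and $j\geq1$.
\begin{enumerate}
\item[(i)] In the full system, the probability that at least $j$ blocks satisfy $\ell^{-d}s(Q)>\rho+Cr/\ell$ is at most
\[
e^{k^{5d}}\,\PP(S_{\ell,r}>\rho)^j+e^{-\sqrt\ell}.
\]
\item[(ii)] In the diluted system, the probability that at least $j$ fed blocks satisfy $\ell^{-d}s(Q)<\rho-Cr/\ell$ is at most
\[
e^{k^{5d}}\big(\PP(S_{\ell,r}<\rho)+e^{-\sqrt\ell}\big)^j+e^{-\sqrt\ell}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
We have $r^2\geq L^2/(4k^4)$. Classify the functions $f:V\to[0,1]$ by the values of $Gf$ on a grid of mesh about $cL/k^4$, rounded down to multiples of $r^2/3$. There are at most $(Ck^4)^{Ck^{4d}}\leq\exp(k^{4d+1})$ classes. By Lemma \ref{lem:potential}(i), if $c$ is small, then $|Gf-Gf'|\leq r^2$ everywhere when $f$ and $f'$ are in the same class.

Choose a representative in each class. Every block is $f$-close for the representative $f$ of the class of $s$. If the block is also fed, it satisfies one of the two conditions of Proposition \ref{prop:donut}(ii). The result follows from Proposition \ref{prop:donut} and a union bound over the representatives and over the at most $2^{k^d}$ sets of $j$ blocks.
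\end{proof}

\section{The limiting density}
\label{sec:density}

Let us define
\[
\rho_*=\inf\Big\{\rho:\lim_{\ell\to\infty}\PP(S_\ell>\rho)=0\Big\}.
\]
Since $S_\ell\leq1$, and $\E S_\ell\geq p$ by Proposition \ref{prop:stationary}(iii), we have $p\leq\rho_*\leq1$. In this section we show that this upper edge is the typical density.

\begin{proposition}
\label{prop:LLN}
Let $\eps>0$. For all $\ell$ large enough and all $r\leq\ell^{1-1/(100d)}$,
\[
\PP(S_\ell>\rho_*+\eps)\leq\exp(-\ell^{1/5})\qquad\text{and}\qquad\PP(S_{\ell,r}<\rho_*-\eps)\leq\exp(-\ell^{1/5}).
\]
\end{proposition}

\subsection{From one scale to all scales}

\begin{lemma}
\label{lem:propagation}
There is a constant $C_1$ such that, for each $\delta\in(0,1/5]$, there exist $a>0$ and $\ell_*$ with the following property. Let $\ell_0\geq\ell_*$, $r_0=\lceil\delta\ell_0\rceil$ and $\rho\in\R$.
\begin{enumerate}
\item[(i)] If $\PP(S_{\ell_0,r_0}>\rho)\leq a$, then $\PP(S_L>\rho+C_1\delta)\leq\exp(-L^{1/5})$ for all large $L$.
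\item[(ii)] If $\PP(S_{\ell_0,r_0}<\rho)\leq a$, then $\PP(S_{L,r}<\rho-C_1\delta)\leq\exp(-L^{1/5})$ for all large $L$ and all $r\leq L^{1-1/(100d)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under \eqref{eq:H}, we claim that
\begin{align}
\PP(S_L>\rho+Cr/\ell)&\leq e^{k^{5d}}\,\PP(S_{\ell,r}>\rho)^k+e^{-\sqrt\ell},\label{eq:recup}\\
\PP(S_{L,\ell}<\rho-Cr/\ell)&\leq e^{k^{5d}}\big(\PP(S_{\ell,r}<\rho)+e^{-\sqrt\ell}\big)^k+e^{-\sqrt\ell}.\label{eq:reclow}
\end{align}
Both are trivial if $\rho\notin[0,1]$. Otherwise, apply Corollary \ref{cor:blocks} with $\eta=\one_V$ and $j=k$. For \eqref{eq:recup}, take all $k^d$ cubes as blocks. For \eqref{eq:reclow}, take the $(k-2)^d$ cubes which are not in the outer layer of the tiling. They lie in the core of $V$ for the width $\ell$, so the density retained by the diluted system is stochastically smaller than $S_{L,\ell}$. In both cases, fewer than $k$ exceptional blocks and the sites outside the blocks make up a fraction at most $C/k\leq Cr/\ell$ of $V$. This proves the claim.

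Now set
\[
k_j=2^j\max(k_*,\lceil1/\delta\rceil),\qquad\ell_{j+1}=k_j\ell_j,\qquad r_{j+1}=\ell_j,\qquad T_j=T_0(\ell_j/\ell_0)^{1/4}.
\]
Then $\ell_j/k_j\leq r_j\leq\ell_j/4$ and $\sum_jr_j/\ell_j\leq4\delta$ for large $\ell_0$. The ratio $\ell_j/\ell_0\geq2^{j(j-1)/2}$ grows faster than any power of $k_jk_{j+1}$. So we can choose $T_0$, and then $\ell_*$, depending only on $\delta$ and $d$, such that for all $j\geq0$,
\[
T_j\geq(k_jk_{j+1})^{5d},\qquad\ell_j\geq(k_jk_{j+1})^{100d},\qquad\sqrt{\ell_j}\geq T_{j+1}+1.
\]
Let $a=e^{-T_0}$ and $\rho_j=\rho+C\sum_{i<j}r_i/\ell_i$, with $C$ as in \eqref{eq:recup}.

Suppose that $\PP(S_{\ell_j,r_j}>\rho_j)\leq e^{-T_j}$, and let $\ell_{j+1}\leq L<\ell_{j+2}$. Then $k=\lfloor L/\ell_j\rfloor$ lies between $k_j$ and $k_jk_{j+1}$, and \eqref{eq:H} holds for $(k,\ell_j,L,r_j)$. By \eqref{eq:recup},
\[
\PP(S_L>\rho_{j+1})\leq e^{-(k-2)T_j}+e^{-\sqrt{\ell_j}}\leq e^{-T_{j+1}}.
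\]
Taking $L=\ell_{j+1}$ and using \eqref{eq:monotone}, we recover the hypothesis at rank $j+1$. So the last bound holds for all $j$. Since $\ell_j=L^{1-o(1)}$, we have $T_{j+1}\geq L^{1/5}$ for large $L$, and (i) follows.

For (ii), take $\rho_j=\rho-C\sum_{i<j}r_i/\ell_i$ and use \eqref{eq:reclow}. The additional term in the parenthesis costs a factor at most $2^k\leq e^{T_j}$, which the bound above allows for. We get $\PP(S_{L,\ell_j}<\rho_{j+1})\leq e^{-T_{j+1}}$ for $\ell_{j+1}\leq L<\ell_{j+2}$. We conclude with \eqref{eq:monotone}, because $\ell_j\geq L^{1-1/(100d)}$ for large $L$.
\end{proof}

The first bound of Proposition \ref{prop:LLN} follows from (i), from \eqref{eq:monotone} and from the definition of $\rho_*$. We also obtain, for every $\eps>0$,
\begin{equation}
\label{eq:edge}
a_\eps:=\liminf_{L\to\infty}\PP(S_L>\rho_*-\eps)>0.
\end{equation}
Indeed, if this failed, (i) would apply with $\rho=\rho_*-\eps$ and $C_1\delta\leq\eps/2$, and would give $\rho_*\leq\rho_*-\eps/2$.

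\subsection{The upper edge is typical}

The idea is the following. No region is denser than $\rho_*$, so a system whose total density is close to $\rho_*$ is nearly uniform. Nearly uniform profiles have very little entropy. Hence the blocks reach density $\rho_*$ almost independently, and by \eqref{eq:edge} each one must do so with probability close to $1$.

\begin{lemma}
\label{lem:edge}
There is a constant $C_2$ such that, for every $\delta\in(0,1/5]$,
\[
\limsup_{\ell\to\infty}\PP\big(S_{\ell,\lceil\delta\ell\rceil}\geq\rho_*-C_2\delta\big)=1.
\]
\end{lemma}

\begin{proof}
Take $C_2=1+2C$, with $C$ as in Proposition \ref{prop:donut}(i). Suppose that the probability in the statement is at most $q<1$ for all large $\ell$, and let $\theta=(1-q)/2$. We shall choose successively $\alpha$ small, $\eps$ small and $k$ large. We then let $\ell\to\infty$ along the multiples of $k^2$. Let $L=k\ell$ and $r=\lceil\delta\ell\rceil$, and consider the full system with $\eta=\one_V$ and all $k^d$ blocks.

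Subdivide the blocks into cubes of side $\ell'=\ell/k^2$, and let $\tilde s$ be the function equal to the average of $s$ on each small cube. Apply Corollary \ref{cor:blocks}(i) to the small cubes, with $j=1$ and with $(k^3,\ell',\lceil\ell'/k^3\rceil)$ in place of $(k,\ell,r)$. If $k$ is large in terms of $\eps$, the definition of $\rho_*$ shows that $\PP(\max\tilde s>\rho_*+\eps)\to0$ as $\ell\to\infty$. Let $\mathcal K$ be the set of configurations $s\in\{0,1\}^V$ such that
\[
\max\tilde s\leq\rho_*+\eps\qquad\text{and}\qquad s(V)\geq(\rho_*-\eps)L^d.
\]
By \eqref{eq:edge}, $\liminf_\ell\PP(s\in\mathcal K)\geq a_\eps$, and $a_\eps$ does not depend on $k$.

For $s\in\mathcal K$ we have $\sum_x|\tilde s(x)-\rho_*|\leq3\eps L^d$. This has two consequences. First, at most $(3\eps/\delta)k^d$ blocks satisfy $s(Q)<(\rho_*-\delta)\ell^d$. Second, $\|\tilde s-\rho_*\|\leq\sqrt{3\eps}$. Apply Lemma \ref{lem:potential}(iv) to $(\tilde s-\rho_*)/\sqrt{3\eps}$ with $J=\lceil\alpha k\rceil$, and Lemma \ref{lem:potential}(ii) to $s-\tilde s$. For $k\geq1/\alpha$, this splits $\mathcal K$ into at most $\exp(C\alpha^dk^d)$ classes such that, for $s$ and $f$ in the same class,
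\[
\|Gs-Gf\|\leq C\sqrt\eps\,\frac{L^2}{\alpha^2k^2}+CL\ell'=C\ell^2\Big(\frac{\sqrt\eps}{\alpha^2}+\frac1k\Big).
\]
By Lemma \ref{lem:potential}(iii), the number of blocks which are not $f$-close is then at most
\[
C\delta^{-d-4}\big(\eps\alpha^{-4}+k^{-2}\big)k^d.
\]

Choose $\alpha$ so that the number of classes is at most $\exp(\theta^2k^d)$. Then choose $\eps$ so that, for all large $k$, the two kinds of exceptional blocks number at most $\theta k^d$ in total. Fix a representative in each class. On $\mathcal G\cap\{s\in\mathcal K\}$, Proposition \ref{prop:donut}(i) shows that, for some representative $f$, at least $(1-\theta)k^d$ of the variables $X_Q^f$ are at least $\rho_*-C_2\delta$. For fixed $f$, these variables are independent, and each one reaches that value with probability at most $q=1-2\theta$. Hoeffding's inequality and a union bound give
\[
a_\eps\leq\exp(\theta^2k^d)\exp(-2\theta^2k^d).
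\]
This is false for large $k$.
\end{proof}

To complete the proof of Proposition \ref{prop:LLN}, choose $\delta$ with $(C_1+C_2)\delta\leq\eps$. Lemma \ref{lem:edge} provides a scale $\ell_0\geq\ell_*$ at which Lemma \ref{lem:propagation}(ii) applies with $\rho=\rho_*-C_2\delta$. This gives the second bound.

\section{A rough global upper bound}
\label{sec:rough}

From now on we take
\[
\ell=k^{100d},\qquad r=\ell/k,\qquad L=k\ell,
\]
and all $k^d$ cubes are blocks. Notice that $L\ell=L^2/k$. We write $\bar f$ for the function equal to the average of $f$ on each block. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $\exp(-k^c)$ for all large $k$. The exponent $c$ depends only on $d$. The threshold for $k$ may depend on $\lambda$ and on fixed parameters such as $\eps$, but not on $\eta$.

Since $\ell^{1/5}=k^{20d}$, Proposition \ref{prop:LLN} and Corollary \ref{cor:blocks} with $j=1$ show that, for fixed $\eps>0$, w.o.p.
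\begin{align}
&\bar s\leq\rho_*+\eps\ \text{ on }V,&&\text{in the full system},\label{eq:localup}\\
&\bar s\geq\rho_*-\eps\ \text{ on every fed block},&&\text{in the diluted system}.\label{eq:locallow}
\end{align}
The second property bounds the odometer over the whole cube.

\begin{theorem}[Rough global upper bound]
\label{thm:rough}
Fix $\eps>0$ and let $\eta$ satisfy \eqref{eq:H}. Let $\psi\geq0$ be a deterministic function vanishing outside $V$, such that $\nu=\eta+\Delta\psi$ satisfies $|\nu|\leq3$ and $\bar\nu\leq\rho_*-\eps$ on $V$. Then, w.o.p., the odometer of the full system satisfies
\[
u\leq\Big(1+\frac1k\Big)\psi+\frac{CL^2}k\quad\text{on }V.
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:abelian}(i), it is enough to treat the diluted system. Assume that \eqref{eq:uw} and \eqref{eq:locallow} hold, and let $\phi=G(\bar\nu-\bar s)$. Since $\psi=G(\eta-\nu)$, Lemma \ref{lem:potential}(ii) gives
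\[
|w-\psi-\phi|\leq CL\ell.
\]
On a fed block, $\Delta\phi=\bar s-\bar\nu\geq0$. If $Q$ is not fed, there is $z\in\partial Q$ with $w(z)<2C_0\ell^2$. Since $\psi\geq0$, we have $\phi(z)\leq CL\ell$. By Lemma \ref{lem:potential}(i), $\phi\leq CL\ell$ on all of $Q$. Finally, $\phi=0$ outside $V$. By the maximum principle, $\phi\leq CL\ell$ everywhere. Hence $w\leq\psi+CL^2/k$, and \eqref{eq:uw} concludes the proof.
\end{proof}

As a first application, we identify the constant $\rho_*$.

\begin{proposition}
\label{prop:critical}
We have $\rho_*=\rho_c$.
\end{proposition}

\begin{proof}
Let $\eta_0$ be i.i.d.\ with values in $\{0,2\}$ and mean $\rho$, and let $\eps>0$ be small. For $k_j=2^j$, let $L_j=k_j^{100d+1}$ and $V_j=\{-L_j/2+1,\dots,L_j/2\}^d$. By Hoeffding's inequality and the Borel--Cantelli lemma, a.s.\ $|\bar\eta_0-\rho|\leq\eps$ on $V_j$ for all large $j$. We condition on such an $\eta_0$.

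Suppose first that $\rho=\rho_*+3\eps$. By \eqref{eq:localup} and Lemma \ref{lem:potential}(ii), the full system in $V_j$ satisfies w.o.p.
\[
w(0)\geq G(\bar\eta_0-\bar s)(0)-CL_j^2/k_j\geq c\eps L_j^2-CL_j^2/k_j.
\]
By \eqref{eq:uw}, the odometer at the origin a.s.\ tends to infinity with $j$. So $\rho\geq\rho_c$, and $\rho_*\geq\rho_c$ follows.

Suppose now that $\rho=\rho_*-3\eps$. Let
\[
\chi_j(z)=\eps\sum_{i=1}^d\big(|z_i|-L_j/4\big)_+^2,\qquad b_j(y)=\Big\lfloor\frac1{2d}\sum_{z\in\partial V_j,\,z\sim y}\chi_j(z)\Big\rfloor\quad(y\in V_j).
\]
We have $0\leq\Delta\chi_j\leq\eps$, and $\chi_j$ vanishes on the middle cube $M_j=\{z:\max_i|z_i|\leq L_j/4\}$. For large $j$, we also have $b_j\geq c\eps L_j^2$ at the sites adjacent to $\partial V_j$. Take $\eta=\eta_0+b_j$ and $\psi=\chi_j\one_{V_j}$. Then $\eta_0-1\leq\nu\leq\eta_0+\eps$ and $G\eta=\psi+G\nu\leq CL_j^2$, so Theorem \ref{thm:rough} applies. Let $U_j$ be the odometer of $\eta_0+b_j$ in $V_j$. Almost surely, for all large $j$, we have $U_j\leq CL_j^2/k_j$ on $M_j$.

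Let $u_i$ be the odometer of $\eta_0$ in $V_i$. We claim that there is an a.s.\ finite $j_0$ such that $u_i\leq U_j$ on $V_j$ whenever $j_0\leq j\leq i$. This holds for $j=i$ by monotonicity. Assume it for $j+1$. Since $\partial V_j\subset M_{j+1}$, each site adjacent to $\partial V_j$ receives at most $CL_{j+1}^2/k_{j+1}$ particles from outside $V_j$. The ratio $L_{j+1}/L_j$ is constant, so this is less than $b_j$ when $j$ is large. Proposition \ref{prop:abelian}(i)--(ii) gives the claim for $j$. Thus $\sup_iu_i(0)\leq U_{j_0}(0)<\infty$. So $\rho\leq\rho_c$, and $\rho_*\leq\rho_c$ follows.
\end{proof}

\section{Strong stabilization}
\label{sec:stab}

Theorem \ref{thm:rough} still allows about $L^2/k$ jumps per site where $\psi$ vanishes. We now rule them out. A visited site keeps a particle with probability at least $p$, so a region with a small odometer acts as an absorbing medium. Each donut in this region then reduces the expected odometer by a constant factor.

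\begin{theorem}[Strong stabilization]
\label{thm:stab}
Under the assumptions of Theorem \ref{thm:rough}, w.o.p.\ the odometer of the full system vanishes at every site whose distance to $\supp\eta\cup\supp\psi$ is at least $Lk^{-1/8}$.
\end{theorem}

\begin{proof}
Let $W=V\setminus(\supp\eta\cup\supp\psi)$ and $U=L^2/\sqrt k$. By Theorem \ref{thm:rough}, w.o.p.\ $u\leq U$ on $W$. Making all sites sleepless shows that $u(z)$ is stochastically dominated by the number of visits to $z$ of $|\eta|$ independent walks killed outside $V$. By \eqref{eq:H}, $|\eta|\leq kL^{d+2}$, so $\E u(z)^2\leq L^C$. By the Cauchy--Schwarz inequality, for large $k$,
\[
\tau:=\max_{z\in W}\E\big[u(z)\one_{\{u(z)>U\}}\big]\leq\exp(-k^c).
\]

Let $\Phi=\E u$, extended by zero outside $V$. Each jump is a fresh uniform step, so $\eta+\Delta\Phi=\E s$ on $V$. For $z\in W$, Proposition \ref{prop:stationary}(iii) gives
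\[
\Delta\Phi(z)\geq p\,\PP(u(z)\geq1)\geq\frac pU\big(\Phi(z)-\tau\big).
\]
Therefore $H=(\Phi-\tau)_+$ vanishes outside $V$ and satisfies
\begin{equation}
\label{eq:massive}
H(z)\leq\Big(1+\frac pU\Big)^{-1}\frac1{2d}\sum_{y\sim z}H(y),\qquad z\in W.
\end{equation}

Fix $z$ as in the statement and let $h=\lceil\sqrt U\rceil$. The cubes $K_i=\{y:\max_j|y_j-z_j|\leq ih\}$ delimit nested donuts $K_{i+1}\setminus K_i$ of width $h$. They satisfy $K_i\cap V\subset W$ for all $i\leq i_0$, with $i_0=\lfloor ck^{1/8}\rfloor$. Let $i<i_0$, start a walk at $y\in K_i$, and let $t$ be the first time at which one of its coordinates has changed by $h$. By \eqref{eq:massive} and optional stopping, at time $t$ or at the exit time from $V$ if it comes first,
\[
H(y)\leq\E\big[(1+p/U)^{-t}\big]\max_{K_{i+1}}H.
\]
Doob's inequality gives $\PP(t\leq h^2/2)\leq1/2$. So the expectation is at most
\[
q:=\tfrac12+\tfrac12(1+p)^{-1/2}<1.
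\]
Going through the $i_0$ donuts, we obtain
\[
\PP(u(z)\geq1)\leq\Phi(z)\leq\tau+q^{i_0}L^C.
\]
Since $L$ is a fixed power of $k$, a union bound over $z$ completes the proof.
\end{proof}

\section{Shape theorem}
\label{sec:shape}

We first prove Theorem \ref{thm:general}. Let $\eta\neq0$ be as in its statement and let $n=|\eta|$. For $\rho\geq\rho_c/2$, let $v_\rho^y$ be the function $v_\rho$ associated with $n\delta_y$. The average $v=\sum_y\frac{\eta(y)}nv_\rho^y$ satisfies $\eta+\Delta v\leq\rho$, so $v_\rho\leq v$. By \eqref{eq:LP}, there is $K'=K'(K,d,\lambda)\geq1$ such that $\eta$, $v_\rho$ and $\nu_\rho$ are supported in $\B(K'N)$ for all these $\rho$.

Let $k$ be the least integer such that $L=k^{100d+1}\geq8K'N$, and let $V$ be a cube of side $L$ centered as close to the origin as possible. For large $N$, we have $L\leq16K'N$ and $\sum_zG\eta(z)\leq CKL^{d+2}$, so \eqref{eq:H} holds. An event which holds w.o.p.\ fails with probability at most $\exp(-N^\gamma)$, for some $\gamma=\gamma(d)>0$. We work with the full system in $V$, and we recall that $\rho_*=\rho_c$. Notice that $v_\rho=G(\eta-\nu_\rho)$.

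\subsection{Proof for the upper bound}

Apply Theorems \ref{thm:rough} and \ref{thm:stab} with $\psi=v_{\rho_c-\eps}$, for which $\nu=\nu_{\rho_c-\eps}$ takes its values in $[0,\rho_c-\eps]$. We obtain that, w.o.p.,
\begin{equation}
\label{eq:uupper}
u\leq(1+1/k)\,v_{\rho_c-\eps}+CL^2/k,
\end{equation}
and that $u$ vanishes at distance at least $Lk^{-1/8}$ from $F_{\rho_c-\eps}\cup\supp\eta$. In particular no particle leaves $V$, so the system in $V$ coincides with the system in $\Z^d$. A visited site belongs to $\supp\eta$ or has a neighbor which topples. Since $Lk^{-1/8}+1\leq\eps N$ for large $N$, the second inclusion in \eqref{eq:inclusions} follows.

\subsection{Proof for the lower bound}

Let $\rho=\rho_c+\eps$. By \eqref{eq:localup}, w.o.p.\ $\bar s\leq\rho-\eps/2$. By \eqref{eq:uw} and $u\geq0$, w.o.p.\ $w\geq-CL^2/k$. Let $\phi=G(\nu_\rho-\bar s)$. Lemma \ref{lem:potential}(ii) gives
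\[
|w-v_\rho-\phi|\leq CL^2/k.
\]
Outside $F_\rho$ we have $v_\rho=0$, hence $\phi\geq-CL^2/k$. On $F_\rho$ we have $-\Delta\phi=\rho-\bar s\geq\eps/2$. The minimum principle yields $\phi\geq\frac\eps2G_{F_\rho}\one-CL^2/k$. With \eqref{eq:uw}, we get
\begin{equation}
\label{eq:ulower}
u\geq(1-1/k)\Big(v_{\rho_c+\eps}+\frac\eps2G_{F_\rho}\one\Big)-CL^2/k.
\end{equation}
If $\B(x,\eps N)\subset F_\rho$, then $G_{F_\rho}\one(x)$ is at least the mean exit time from this ball, which is at least $\eps^2N^2$. For large $N$ it follows that $u(x)>0$. This is the first inclusion in \eqref{eq:inclusions}.

\subsection{The density of sleeping particles}

Let $\rho_c/2\leq\rho<\rho'$. By definition, $v_{\rho'}\leq v_\rho$. On $\{v_\rho>0\}$ we have $\Delta(v_\rho-v_{\rho'})\geq\rho-\rho'$, and the difference vanishes elsewhere. Hence
\[
0\leq v_\rho-v_{\rho'}\leq(\rho'-\rho)G\one\leq C(\rho'-\rho)L^2.
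\]
We use \eqref{eq:uupper} and \eqref{eq:ulower} with a small $\eps'>0$ in place of $\eps$, together with \eqref{eq:uw}. Since $w$ and all the $v_\rho$ are bounded above by $G\eta$, w.o.p.
\[
\sum_x|w(x)-v_{\rho_c}(x)|\leq C(\eps'+1/k)L^{d+2}+\frac Ck\sum_xG\eta(x)\leq CK(\eps'+1/k)L^{d+2}.
\]
On $V$ we have $s-\nu_{\rho_c}=\Delta(w-v_{\rho_c})$. By the upper bound, $s$ and $\nu_{\rho_c}$ are w.o.p.\ supported in $\B(2K'N)$. So we may multiply $\varphi$ by a smooth cutoff and assume that it vanishes outside the ball of radius $3K'$. Summing by parts,
\[
\Big|\sum_x(s-\nu_{\rho_c})(x)\varphi(x/N)\Big|\leq C'N^{-2}\sum_x|w(x)-v_{\rho_c}(x)|\leq C''(\eps'+1/k)N^d,
\]
where $C'$ and $C''$ depend only on $\varphi$, $K$, $d$ and $\lambda$. Taking $\eps'$ small proves \eqref{eq:weak}, and with it Theorem \ref{thm:general}.

\subsection{Proofs of Theorem \ref{thm:ball} and Corollary \ref{cor:quadrature}}

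For Theorem \ref{thm:ball}, apply Theorem \ref{thm:general} with $\eta=n\delta_0$, $N=n^{1/d}$ and $K=1$. We let $\eps$ run through a sequence tending to zero, and $\varphi$ through a countable family of smooth functions which is dense for uniform convergence on compact sets. Both assertions follow from \eqref{eq:LP} and the Borel--Cantelli lemma.

For Corollary \ref{cor:quadrature}, the same argument reduces the problem to the convergence of the deterministic functions $\nu_{\rho_c}(\lfloor Nx\rfloor)$. Here $|\eta-\nu_{\rho_c}|\leq1$. By Lemma \ref{lem:potential}(i), the functions $N^{-2}v_{\rho_c}(N\,\cdot)$ are uniformly Lipschitz, and their supports are uniformly bounded. From any sequence of values of $N$ tending to infinity, we can therefore extract a subsequence along which they converge uniformly to some $v\geq0$, while $\nu_{\rho_c}(\lfloor Nx\rfloor)$ converges weak-$*$ to some $f$. The limits satisfy
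\[
0\leq f\leq\rho_c,\qquad f=\rho_c\ \text{a.e.\ on }\{v>0\},\qquad\frac1{2d}\sum_i\partial_i^2v=f-\one_\Omega.
\]
By elliptic regularity, $v\in W^{2,q}$ for all finite $q>1$. So $v$ is $C^1$ and its second derivatives vanish a.e.\ on $\{v=0\}$. On that set $f=\one_\Omega$ a.e., which forces $f=0$ because $\rho_c<1$. Thus $f=\rho_c\one_{\{v>0\}}$ and $v$ solves \eqref{eq:obstacle}. If $v'$ is another solution, then
\[
\int|\nabla(v-v')|^2=-2d\rho_c\int(v-v')\big(\one_{\{v>0\}}-\one_{\{v'>0\}}\big)\leq0,
\]
so $v=v'$. The limit is therefore unique, which completes the proof.

\subsection{Auxiliary proofs}
\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lem:count}]
Let $Y$ be the number of transitions in $\mathcal E$ made by one complete trajectory. The Markov property gives $\E_y\binom Yj\leq g(y)\Gamma^{j-1}$ for $j\geq1$. For $|\theta|\leq1/(8\Gamma)$, expand $e^{\theta Y}=\sum_j(e^\theta-1)^j\binom Yj$. It follows that $\phi_\theta(y)=\log\E_ye^{\theta Y}$ satisfies
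\[
|\phi_\theta(y)-\theta g(y)|\leq C\theta^2\Gamma g(y).
\]
Let $Z_t$ and $s_t$ be the count and the configuration after $t$ moves. The process $\exp(\theta Z_t+s_t\cdot\phi_\theta)$ is a positive martingale. So, with probability at least $1-e^{-T}$,
\[
\theta Z+s\cdot\phi_\theta\leq\eta\cdot\phi_\theta+T.
\]
We use this for $\theta=\pm\theta_0$, where $\theta_0=c\kappa/\Gamma$ and $c$ is small. With probability at least $1-2e^{-T}$,
\[
|Z-(\eta-s)\cdot g|\leq\frac\kappa4(\eta+s)\cdot g+\frac T{\theta_0}.
\]
Since $Z\geq0$, this inequality implies $s\cdot g\leq2\eta\cdot g+2T/\theta_0$. Substituting this bound in the right-hand side proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:potential}]
Take $V=\{1,\dots,L\}^d$. Extend $f$ to a function $\hat f$ on the torus $(\Z/(2L+2)\Z)^d$ which is odd in each coordinate. Let $\pi_t$ be the heat kernel of the continuous-time walk on this torus. By the reflection principle, $Gf=\int_0^\infty\pi_t*\hat f\,dt$ on $V\cup\partial V$. For a coordinate vector $\mathbf e$, couple two walks started at $0$ and $\mathbf e$ as follows. Their $\mathbf e$-coordinates move independently until they meet, and their other coordinates move together. The mean meeting time is at most $CL$, so
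\begin{equation}
\label{eq:gradient}
\int_0^\infty\sum_z|\pi_t(z+\mathbf e)-\pi_t(z)|\,dt\leq CL.
\end{equation}
This gives (i).

For (ii), $\hat f$ has sum zero on each cube of the tiling and on each of its reflections. When computing $\pi_t*\hat f(x)$, we may therefore subtract from $\pi_t(x-\cdot)$ its average on each such cube. The $\ell^1$ Poincar\'e inequality on a cube of side $\ell$ then gives
\[
|\pi_t*\hat f(x)|\leq C\ell\sum_{\mathbf e}\sum_z|\pi_t(z+\mathbf e)-\pi_t(z)|,
\]
and we conclude with \eqref{eq:gradient}.

For (iii), let $n=\lfloor r^2/2\rfloor$ and let $p_n$ be the $n$-step transition kernel on $\Z^d$. The Markov property gives $|Gf(z)|\leq n+\sum_yp_n(z,y)|Gf(y)|$. If $z_Q\in\partial Q$ satisfies $|Gf(z_Q)|>r^2$, then by Jensen's inequality
\[
\sum_yp_n(z_Q,y)\,Gf(y)^2\geq r^4/4.
\]
We have $p_n(z,y)\leq Cn^{-d/2}e^{-c|z-y|^2/n}$, and any cube of side $\ell\geq\sqrt n$ contains a bounded number of the points $z_Q$, counted with multiplicity. Hence $\sum_Qp_n(z_Q,y)\leq Cr^{-d}$ for every $y$. Summing the last display over $Q$ proves (iii).

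For (iv), the products of sines $\prod_i\sin(\pi j_ix_i/(L+1))$, $j\in\{1,\dots,L\}^d$, form an orthogonal basis of eigenvectors of $G$. The eigenvalues are positive and at most $CL^2/|j|_\infty^2$. For $1\leq2^i\leq J$, let $E_i$ be the span of the eigenvectors with $2^{-i-1}J<|j|_\infty\leq2^{-i}J$. Its dimension is at most $(2^{-i}J)^d$. By the usual volume bound, its unit ball can be split into at most $(C8^i)^{\dim E_i}$ pieces of diameter at most $8^{-i}$. We classify $h$ according to the pieces which contain its projections on the spaces $E_i$. The logarithm of the number of classes is at most
\[
C\sum_i(i+1)2^{-id}J^d\leq CJ^d.
\]
If $h$ and $h'$ are in the same class, then
\[
\|Gh-Gh'\|\leq\sum_i8^{-i}\,\frac{C4^iL^2}{J^2}+\frac{CL^2}{J^2}\leq\frac{CL^2}{J^2},
\]
where the second term accounts for the eigenvectors with $|j|_\infty>J$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS}
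{\sc Armstrong, S.~N., and Smart, C.~K.}
Quantitative stochastic homogenization of elliptic equations in nondivergence form.
{\em Arch. Ration. Mech. Anal. 214} (2014), 867--911.

\bibitem{AFG}
{\sc Asselah, A., Forien, N., and Gaudilli\`ere, A.}
The critical density for activated random walks is always less than 1.
{\em Ann. Probab. 52} (2024).

\bibitem{AG}
{\sc Asselah, A., and Gaudilli\`ere, A.}
Sublogarithmic fluctuations for internal DLA.
{\em Ann. Probab. 41} (2013), 1160--1179.

\bibitem{CCPR}
{\sc Chenavier, N., Coupier, D., Penner, K., and Rousselle, A.}
IDLA with sources in a hyperplane of $\Z^d$.
arXiv:2403.12590 (2024).

\bibitem{Forien}
{\sc Forien, N.}
A new proof of superadditivity and of the density conjecture for activated random walks on the line.
arXiv:2502.02579 (2025).

\bibitem{HJJ}
{\sc Hoffman, C., Johnson, T., and Junge, M.}
The density conjecture for activated random walk.
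arXiv:2406.01731 (2024).

\bibitem{HRS}
{\sc Hoffman, C., Richey, J., and Son, H.}
Local density of activated random walk on $\Z$.
arXiv:2601.07816 (2026).

\bibitem{JLS}
{\sc Jerison, D., Levine, L., and Sheffield, S.}
Logarithmic fluctuations for internal DLA.
{\em J. Amer. Math. Soc. 25} (2012), 271--301.

\bibitem{JJM}
{\sc Johnson, T., Junge, M., and Meisel, J.}
Stationary activated random walk: regularity, heavy tails, and remixing.
arXiv:2609.31843 (2026).

\bibitem{JKM}
{\sc Junge, M., Kaufman, H., and Meisel, J.}
Scaling limit and density conjecture for activated random walk on the complete graph.
arXiv:2604.04747 (2026).

\bibitem{KT}
{\sc Kolmogorov, A.~N., and Tikhomirov, V.~M.}
$\eps$-entropy and $\eps$-capacity of sets in function spaces.
{\em Uspekhi Mat. Nauk 14} (1959), 3--86.

\bibitem{LBG}
{\sc Lawler, G.~F., Bramson, M., and Griffeath, D.}
Internal diffusion limited aggregation.
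{\em Ann. Probab. 20} (1992), 2117--2140.

\bibitem{LawlerLimic}
{\sc Lawler, G.~F., and Limic, V.}
{\em Random walk: a modern introduction}.
Cambridge University Press, 2010.

\bibitem{LL}
{\sc Levine, L., and Liang, F.}
Exact sampling and fast mixing of activated random walk.
{\em Electron. J. Probab. 29} (2024).

\bibitem{LP09}
{\sc Levine, L., and Peres, Y.}
Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile.
{\em Potential Anal. 30} (2009), 1--27.

\bibitem{LP10}
{\sc Levine, L., and Peres, Y.}
Scaling limits for internal aggregation models with multiple sources.
{\em J. Anal. Math. 111} (2010), 151--219.

\bibitem{LS21}
{\sc Levine, L., and Silvestri, V.}
How far do activated random walkers spread from a single source?
{\em J. Stat. Phys. 185} (2021).

\bibitem{LS24}
{\sc Levine, L., and Silvestri, V.}
Universality conjectures for activated random walk.
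{\em Probab. Surv. 21} (2024), 1--27.

\bibitem{PT}
{\sc Popov, S., and Teixeira, A.}
Soft local times and decoupling of random interlacements.
{\em J. Eur. Math. Soc. 17} (2015), 2545--2593.

\bibitem{Rolla}
{\sc Rolla, L.~T.}
Activated random walks on $\Z^d$.
{\em Probab. Surv. 17} (2020), 478--544.

\bibitem{RS}
{\sc Rolla, L.~T., and Sidoravicius, V.}
Absorbing-state phase transition for driven-dissipative stochastic dynamics on $\Z$.
{\em Invent. Math. 188} (2012), 127--150.

\bibitem{RSZ}
{\sc Rolla, L.~T., Sidoravicius, V., and Zindy, O.}
Universality and sharpness in activated random walks.
{\em Ann. Henri Poincar\'e 20} (2019), 1823--1835.

\bibitem{Sakai}
{\sc Sakai, M.}
Solutions to the obstacle problem as Green potentials.
{\em J. Analyse Math. 44} (1984/85), 97--116.

\bibitem{ST}
{\sc Stauffer, A., and Taggi, L.}
Critical density of activated random walks on transitive graphs.
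{\em Ann. Probab. 46} (2018), 2190--2220.

\end{thebibliography}

\end{document}
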